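# Uniform convergence of multipole Green functions: the exact boundary condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nguyen Quang Dieu and Thomas proved that weakly convergent multipole Green functions of a bounded hyperconvex domain converge in capacity, and that they converge locally uniformly off the poles if no pole escapes to the boundary. We determine which decay of the exhaustion function allows this restriction to be removed. If the exhaustion is bounded in modulus by $h(\log 1/\delta)$, where $\delta$ is the boundary distance, it suffices that $\int_L^{L^2}h^{1/(n-1)}\to0$ as $L\to\infty$. In dimension $n\ge3$ this condition on $h$ is also necessary.

## 1. Introduction

Throughout, $\Omega$ is a bounded domain in $\mathbb C^n$, $n\ge2$, and $\delta(z)$ is the distance from $z$ to $\partial\Omega$. The domain is *hyperconvex* if it carries a negative continuous plurisubharmonic (psh) function tending to $0$ at the boundary. For a finite set $S\subset\Omega$, put
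$$G_S=\sup\{u\in PSH(\Omega):\ u\le0,\ u\le\log|z-a|+O(1)\text{ near each }a\in S\},$$
and write $G_w$ when $S=\{w\}$. We consider sequences $S_k\in\Omega^N$ of $N$-tuples with distinct entries which converge to some $S\in\overline\Omega^N$. The set of entries of $S$ is denoted by $\pi(S)$.

Our starting point is the following part of the main theorem of Nguyen Quang Dieu and Thomas.

**Theorem 1.1** ([NT, Theorem 1.5]). *Let $\Omega$ be hyperconvex, $S_k\to S\in\overline\Omega^N$, and $G_{S_k}\to g\in PSH(\Omega)$ in $L^1_{loc}$. Then $G_{S_k}\to g$ in capacity. If $S\in\Omega^N$, the convergence is locally uniform on $\overline\Omega\setminus\pi(S)$.*

They observe that locally uniform convergence on $\Omega\setminus\pi(S)$ would follow for every $S$ if $G_w\to0$ locally uniformly as $w\to\partial\Omega$. They record the folklore conjecture that this holds on every hyperconvex domain. Convergence in capacity always holds [Cz].

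Locally uniform convergence was obtained by Coman [Co] using peak functions, and by Herbort [H1, H2], Błocki [B2] and Chen [Ch] under decay conditions on an exhaustion $\rho$. The weakest decay condition we know of comes from the estimates of Chen and Zheng [CZ, Section 2]:
$$-\rho\le C(\log 1/\delta)^{-\alpha},\qquad \alpha>\tfrac12\Big(n-1+\sqrt{(n-1)(n+3)}\Big).$$
Chen and Xiong [CX] treat arbitrary rates of decay, but their one-sided estimate does not bound $G_w$ on compact sets.

**Definition 1.2.** A *gauge* is a nonincreasing function $h(L)$, defined for large $L$, such that $L^{-n}\le h(L)\to0$. The domain $\Omega$ is *$h$-hyperconvex* if it carries a continuous psh function $\rho<0$ with $-\rho\le Ch(\log1/\delta)$ near $\partial\Omega$.

Every hyperconvex domain is $h$-hyperconvex for some gauge. The decisive condition is
$$\lim_{L\to\infty}\int_L^{L^2}h(x)^{1/(n-1)}\,dx=0.\tag{$*$}$$

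**Theorem 1.3.** *Let $n\ge2$, and let $\Omega$ be $h$-hyperconvex for a gauge satisfying $(*)$.*

(a) *$G_w\to0$ locally uniformly on $\Omega$ as $w\to\partial\Omega$.*

(b) *If $S_k\to S\in\overline\Omega^N$ and $G_{S_k}\to g\in PSH(\Omega)$ in $L^1_{loc}$, then $G_{S_k}\to g$ locally uniformly on $\Omega\setminus\pi(S)$.*

For $n\ge3$, no other gauge has this property.

**Theorem 1.4.** *Let $n\ge3$, and let $h$ be a gauge for which $(*)$ fails. There are an $h$-hyperconvex domain $\Omega\subset\mathbb C^n$ and points $w_k\to w\in\partial\Omega$ such that $G_{w_k}$ tends to $0$ in $L^1_{loc}$ but not locally uniformly.*

In particular the folklore conjecture fails for $n\ge3$, and the transition occurs at an explicit rate.

**Corollary 1.5.** *Let $n\ge3$ and write $L=\log1/\delta$. Both conclusions of Theorem 1.3 hold if $\Omega$ has a continuous psh function $\rho<0$ with $\rho=o\big((L\log L)^{1-n}\big)$. Both can fail if $o$ is replaced by $O$.*

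**Remarks.**

(a) The Dini condition $\int^\infty h^{1/(n-1)}<\infty$ implies $(*)$. It is strictly stronger, as $h=(L\log L\log\log L)^{1-n}$ shows.

(b) The normalization $h\ge L^{-n}$ costs nothing in Theorem 1.3, since $\max(h,L^{-n})$ satisfies $(*)$ whenever $h$ does.

(c) The construction for Theorem 1.4 needs three variables. We do not know whether $(*)$ is necessary when $n=2$.

The main step for Theorem 1.3 is to bound the oscillations of $G_w$ at all scales simultaneously. It combines Kiselman's attenuation of singularities [K1, K2] with a quasi-additivity property of the Monge–Ampère capacity. We derive the latter from a Hardy inequality, as is done in linear potential theory (see [AE]). The two ends of the range of scales are treated as in [H1, B2, Ch, CX].

The domain of Theorem 1.4 is built around curves of very high multiplicity at the poles. This resembles Miranda's examples of small Seshadri constants [La, Section 5.2].

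## 2. Proof of Theorem 1.3

Let $\Omega$ be hyperconvex of diameter $R$, and normalize $d^c$ so that $(dd^c\log|z|)^n$ has mass $1$. We use four standard facts.

**(F1)** [De] The function $G_w$ is continuous and maximal off $w$, tends to $0$ at $\partial\Omega$, and satisfies $G_w\ge\log(|z-w|/R)$. For $A>0$, the measure $(dd^c\max(G_w,-A))^n$ has mass $1$ and is carried by $\{G_w=-A\}$.

**(F2)** Let $W\Subset\Omega$ be open and $U$ psh near $\overline W$, with $U\le G_w$ on $\partial W$. If $w\in\overline W$, assume also that $U\le\log|z-w|+O(1)$. Then $U\le G_w$ on $W$. This follows by gluing $\max(U,G_w)$ to $G_w$.

**(F3)** [Kl, Chapter 4] If $F\subset\Omega$ is a finite union of closed balls, its relative extremal function $\omega_F$ is continuous and psh. It equals $-1$ on $F$ and tends to $0$ at $\partial\Omega$. The measure $(dd^c\omega_F)^n$ is carried by $F$, and we denote its mass by $\operatorname{cap}F$.

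**(F4)** [B1] If $\omega,v\le0$ are bounded continuous psh functions and $\omega\to0$ at $\partial\Omega$, then
$$\int|\omega|^n(dd^cv)^n\le n!\,\|v\|_\infty^{n-1}\int|v|(dd^c\omega)^n.$$

We begin with the Hardy inequality.

**Lemma 2.1.** *There are $\varepsilon_n\in(0,1)$ and $C_n>0$ with the following property. Let $u,V$ be finite, negative, continuous psh functions, with $u\to0$ at $\partial\Omega$. Put $\tau=-\log(-V)$ and $\eta=e^{\Lambda(\tau)}$, where $\Lambda\in C^1(\mathbb R)$ and $|\Lambda'|\le\varepsilon_n$. Then*
$$\int_{\{u\le-\eta\}}\eta^n(dd^c\tau)^n\le C_n\int_\Omega(dd^cu)^n.$$

*Proof.* Put $B=2(n+4)^2$, $\varepsilon_n=1/(3B)$ and $\gamma(r)=r^3(1+r)^{-7/2}$, so that $-\frac12\le r\gamma'/\gamma\le3$. For $t>0$, let $p=\max(-u-t,0)$, which has compact support. Define
$$A_0=\int_0^{p/\eta}\gamma(r)\frac{dr}r,\qquad A_k=p^k\gamma(p/\eta)\quad(1\le k\le n).$$
As functions of $(p,\tau)$ with $p>0$, they satisfy, for $1\le k\le n$,
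$$|\partial_pA_k|\le\frac{(n+3)A_k}p,\quad \partial_pA_{k-1}\ge\frac{A_k}{2p^2},\quad|\partial_\tau A_k|\le\frac{A_k}B,\quad|\partial_\tau A_{k-1}|\le\frac{A_k}{Bp}.$$

Suppose first that $u$ and $V$ are smooth near the support of $p$. Let $T=(dd^c\tau)^{k-1}\wedge(dd^cu)^{n-k}$. Let $\alpha^2$ and $\beta^2$ be the densities of $p^{-2}du\wedge d^cu\wedge T$ and $d\tau\wedge d^c\tau\wedge T$. By Stokes' theorem and the Cauchy–Schwarz inequality,
$$\begin{aligned}\int(A_k\,dd^c\tau-BA_{k-1}\,dd^cu)\wedge T&=\int(-dA_k\wedge d^c\tau+B\,dA_{k-1}\wedge d^cu)\wedge T\\&\le\int A_k\Big(\frac{\beta^2}B+(n+4)\alpha\beta-(n+4)^2\alpha^2\Big)\le\frac12\int A_k\beta^2.\end{aligned}$$
Since $d\tau\wedge d^c\tau\le dd^c\tau$, we get $\int A_k\,dd^c\tau\wedge T\le2B\int A_{k-1}\,dd^cu\wedge T$. Iterating,
$$\int A_n(dd^c\tau)^n\le(2B)^n\int A_0(dd^cu)^n.$$

This inequality passes to continuous $u,V$ by regularization, because Monge–Ampère measures converge weakly under uniform convergence. Finally, $A_0$ is bounded and $A_n\ge\gamma(1)\eta^n$ where $p\ge\eta$. Let $t\to0$ and apply Fatou's lemma. ∎

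From now on $\Omega$ is as in Theorem 1.3. We scale $\rho$ so that $-\rho\le h(\log1/\delta)$ near the boundary.

Put $b_j^0=2^jh(2^j)^{1/(n-1)}$ for large $j$. Condition $(*)$ implies that $\sum_{J/2\le j\le6J}b_j^0\to0$. With $\varepsilon=\varepsilon_n/8$, define
$$b_j=\sum_i2^{-\varepsilon|i-j|}b_i^0,\qquad s_j=(2^{-j}b_j)^{n-1}>h(2^j).$$
Then $|\log_2(b_{j+1}/b_j)|\le\varepsil on$ holds with $\varepsilon$ as just chosen, that is, $2^{-\varepsilon}\le b_{j+1}/b_j\le2^\varepsilon$. Consequently, for large $j$,
$$2^{(n-1)/2}\le s_j/s_{j+1}\le4^{n-1},\qquad \delta>e^{-2^j}\ \text{ on }\{\rho\le-s_j\}.\tag{2.1}$$
Moreover,
$$B_J:=\sum_{j=J-2}^{5J}b_j\le C\sum_{J/2\le i\le6J}b_i^0+CJ2^{-\varepsilon J/2}\longrightarrow0.\tag{2.2}$$

**Lemma 2.2.** *Let $w\in\Omega$, and let $\eta_i>0$ satisfy $2^{-\varepsilon}\le\eta_{i+1}/\eta_i\le2^\varepsilon$. For finitely many large $i$, let*
$$F_i\subset\{s_{i+2}<-\rho<s_{i-1}\}\cap\{G_w<-\eta_i\}$$
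*be a finite union of closed balls. Then $\sum_i\eta_i^n\operatorname{cap}F_i\le C$, where $C$ depends only on $n$.*

*Proof.* Let $V=-\sqrt{-\rho}+\sum_i\sqrt{s_i}\,\omega_{F_i}$. Since $|\omega_{F_i}|\le\min(1,|\rho|/s_{i+2})$, summing two geometric series gives
$$\sqrt{-\rho}\le-V\le C\sqrt{-\rho}.$$
Hence, on $F_i$, the function $\tau=-\log(-V)$ is within a constant of $\tau_i=-\frac12\log s_i$. Also
$$(dd^c\tau)^n\ge|V|^{-n}(dd^cV)^n\ge c\sum_i(dd^c\omega_{F_i})^n.$$

As $\tau_{i+1}-\tau_i\ge\frac14\log2$, there is a $C^1$ function $\Lambda$ with $\Lambda(\tau_i)=\log\eta_i$ and $|\Lambda'|\le8\varepsilon$. After subtracting a constant from $\Lambda$, we have $c\eta_i\le e^{\Lambda(\tau)}\le\eta_i$ on $F_i$. Apply Lemma 2.1 to $u=\max(G_w,-A)$ with $A$ large. ∎

Fix a compact set $K\subset\Omega$. Below, $a\in K$, the pole $w$ is so close to $\partial\Omega$ that $|w-a|\ge d:=\frac12\operatorname{dist}(K,\partial\Omega)$, and all scale indices exceed a large $j_0$. The constants and $j_0$ are independent of $a$ and $w$.

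By (F1) and maximality, there is $C_1$ such that
$$G_a\ge C_1\rho\quad\text{near }\partial\Omega,\text{ uniformly for }a\in K.\tag{2.3}$$
Put
$$u=G_w,\qquad \mathbb B_j=\overline B(a,Re^{-2^j}),\qquad M_j=\max_{\mathbb B_j}u,\qquad \mu_j=(dd^c\max(G_a,-2^j))^n.$$
Thus $\mu_j$ is a probability measure on $\mathbb B_j$. The next lemma is the key estimate.

**Lemma 2.3.** *Let $\Delta_j=M_{j+2}-M_{j+3}$. For every $\lambda>0$,*
$$\sum_{j:\ \Delta_j\ge\lambda b_j}b_j\le C\lambda^{-n}.$$

*Proof.* Fix $j$ with $\Delta_j\ge\eta:=\lambda b_j$. As in [NT, Lemma 2.2], we use deformations that fix the pole. Let
$$\ell(z)=\frac{\langle z-w,a-w\rangle}{R|a-w|}.$$
Then $|\ell|\le1$ on $\Omega$, $\ell(w)=0$, and $|\ell|\ge d/(2R)$ on $B(a,d/2)$. Define
$$U(z)=\inf_{L>\max(2^j,\,-\log\delta(z))}\Big\{\max_{|\xi|\le e^{-L}}u(z+\ell(z)\xi)+\eta(2^{-j}L-1)\Big\}.$$

The expression in braces is psh in $(z,\sigma)$, where $L=\operatorname{Re}\sigma$. The admissible pairs $(z,\sigma)$ form a pseudoconvex open set whose fibres are half-planes. Hence $U$ is psh, by Kiselman's minimum principle [K1].

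We have $U\le\log|z-w|+O(1)$ near $w$. By (2.1),
$$U\le0\ \text{ on }\{\rho\le-s_j\},\qquad U\le2^{k+1}\eta\ \text{ on }\{\rho\le-s_{j+k+1}\}\quad(k\ge0).$$
Next,
$$U\ge u+\eta\quad\text{on }\mathbb B_{j+3}.\tag{2.4}$$
Indeed, if $L\ge2^{j+1}$, the second term in braces is at least $\eta$. If $L\le2^{j+1}$, the ball $B(z,|\ell(z)|e^{-L})$ contains $\mathbb B_{j+2}$, so the first term is at least $M_{j+2}\ge u(z)+\eta$.

Let $\varphi$ be a continuous monotone function of $\rho$, equal to $\eta/2$ on $\{\rho\le-s_j\}$ and to $2^{k-1}\eta$ on $\{\rho=-s_{j+k}\}$. The set $W=\{u<-\varphi\}$ is relatively compact in $\Omega$. On
$$E_k=\partial W\cap\{s_{j+k+1}\le-\rho\le s_{j+k}\}$$
we have $2^{k-1}\eta\le-u\le2^k\eta$. Only finitely many $E_k$ are nonempty. Cover each by a finite union of closed balls
$$F_{j,k}\subset\{s_{j+k+2}<-\rho<s_{j+k-1}\}\cap\{u<-2^{k-2}\eta\},$$
and put $\psi=3\eta\sum_k2^k\omega_{F_{j,k}}$.

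The bounds on $U$ give $U+\psi-\eta/2\le u$ on $\partial W$, hence on $W$ by (F2). On $\mathbb B_{j+3}$, (2.4) gives $u\le-\eta$, so $\mathbb B_{j+3}\subset W$. Using (2.4) again, we find that $\psi\le-\eta/2$ on $\mathbb B_{j+3}$.

On the other hand, (F4), (2.3) and (2.1) give
$$\int|\omega_{F_{j,k}}|^nd\mu_{j+3}\le C2^{j(n-1)}s_{j+k}\operatorname{cap}F_{j,k}\le Cb_j^{n-1}2^{-kn/4}\operatorname{cap}F_{j,k}.$$
Taking the norm of $\psi$ in $L^n(\mu_{j+3})$, we obtain
$$\lambda b_j^{1/n}\le C\sum_k2^{-k/4}c_{j,k}^{1/n},\qquad c_{j,k}=(2^{k-2}\lambda b_j)^n\operatorname{cap}F_{j,k}.$$

For each fixed $k$, Lemma 2.2 with $\eta_i=2^{k-2}\lambda b_{i-k}$ gives $\sum_jc_{j,k}\le C$. Minkowski's inequality in $\ell^n$ completes the proof. ∎

The finest scales are handled by a simpler translation argument.

**Lemma 2.4.** *Let $p\ne q$ be points of $\Omega$ with $\rho(q)\le-s_i$, and let $m=\sup_{\{\rho=-s_i\}}|G_p|$. Then*
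$$G_p\le G_p(q)+m\quad\text{on }\overline B(q,e^{-2^i}|q-p|/R).$$

*Proof.* Let $\ell(z)=\langle z-p,q-p\rangle/(R|q-p|)$ and $|\xi|\le e^{-2^i}$. By (2.1) and (F2), we have $G_p(z+\ell(z)\xi)-m\le G_p(z)$ on $\{\rho\le-s_i\}$. Take $z=q$. ∎

*Proof of Theorem 1.3.* (a) Put $t=|G_a(w)|$, and let $J$ be the least index with $2C_1s_J<t$. By (2.3), $J\to\infty$ as $w\to\partial\Omega$, uniformly for $a\in K$. Also $t\le Cs_J$ and $\rho(w)<-s_J$. We split the scales into three ranges.

*Coarse scales.* Apply (F4) to $\omega=\max(u,-A)$ and $v=\max(G_a,-2^J)$, and let $A\to\infty$. This gives
$$|M_J|^n\le n!\,2^{J(n-1)}t\le Cb_J^{n-1}.$$

*Intermediate scales.* By Lemma 2.3,
$$M_J-M_{5J+1}=\sum_{j=J-2}^{5J-2}\Delta_j\le\int_0^\infty\min(B_J,C\lambda^{-n})\,d\lambda\le CB_J^{1-1/n}.$$

*Fine scales.* Lemma 2.4 with $(p,q,i)=(a,w,J)$ shows that $G_a<-t/2$ on $\overline B(w,e^{-2^J}d/R)$. On the boundary of this ball $u\ge-2^{J+1}$. By maximality, $u\ge2^{J+2}G_a/t$ outside the ball.

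The set $\{\rho=-s_{5J}\}$ lies outside the ball, because $|G_a|<t/2$ there. So on this set
$$|u|\le2^{J+1}s_{5J}/s_J\le2^{1-J}.$$
Lemma 2.4 with $(p,q,i)=(w,a,5J)$ now gives $M_{5J+1}-u(a)\le2^{1-J}$.

Adding the three estimates,
$$|G_w(a)|\le CB_J^{1-1/n}+2^{1-J},$$
which tends to $0$ by (2.2).

(b) Split $S_k$ into the poles $S'_k$ with interior limits and the poles $S''_k$ with boundary limits. Then
$$G_{S'_k}+\sum_{w\in S''_k}G_w\le G_{S_k}\le G_{S'_k}.$$
By (a), $G_{S_k}-G_{S_k'}\to0$ locally uniformly off the poles and in $L^1_{loc}$. Thus $G_{S'_k}\to g$ in $L^1_{loc}$, and the last assertion of Theorem 1.1 applies to $S'_k$. ∎

## 3. Proofs of Theorem 1.4 and Corollary 1.5

In this section $n\ge3$, the notation of Section 2 is released, and $\|\cdot\|$ is the maximum norm. For a large number $L$, put $\kappa=L^{-1/(10n)}$. We first extract well separated scales from a gauge that violates $(*)$.

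**Lemma 3.1.** *Suppose $(*)$ fails, and let $A\ge1$. There is $c>0$ such that, for arbitrarily large $L$, one can find integers $L_j,m_j$ $(1\le j\le J)$ with $m_j^{1-n}\le h(AL_j)$ and*
$$L\le L_j\le m_j\le L/\kappa,\qquad \frac{L_{j+1}}{L_j}\ge32,\qquad\frac{m_{j+1}}{m_j}\ge32,\qquad c\le\sum_j\frac{L_j}{m_j}\le\frac12.\tag{3.1}$$

*Proof.* Let $g(x)=h(Ax)^{1/(n-1)}$. The interval $[L/A,L^2/A]$ is covered by boundedly many intervals $[L',L'^{\,1+1/(30n)}]$. Hence, for arbitrarily large $L$, the sum of $2^ig(2^i)$ over $L\le2^i\le L/\sqrt\kappa$ is bounded below by a positive constant.

The same is true for the weights $e_i=2^i/\mu_i\le\frac14$, where $\mu_i=\max(2^{i+2},\lceil1/g(2^i)\rceil)$ is nondecreasing. Discard the indices with $e_i<\sqrt\kappa$. Their total weight is $o(1)$, and the remaining indices have $\mu_i\le L/\kappa$.

Now repeatedly select a remaining index $i$ of largest weight, and discard every $i'$ for which $2^{i'}/2^i$ or $\mu_{i'}/\mu_i$ lies in $(1/32,32)$. There are at most nine indices of the first kind. Those of the second kind satisfy $2^{i'}\le32\cdot2^i$ and $e_{i'}\le32\cdot2^{i'}/\mu_i$. So each step discards a weight of at most $Ce_i$.

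Stop when no index remains or when the selected weight reaches $\frac14$. The selected pairs $(2^i,\mu_i)$ are the required $(L_j,m_j)$. ∎

Given data satisfying (3.1), put
$$\eta_j=L_j/m_j\ge\kappa,\qquad\eta=\sum_j\eta_j,\qquad t_j=m_j^{1-n}.$$
Note that $J\le\log L$. Write $x=z_n$, $X=\log|x|$ and $a=(0,\dots,0,e^2)$. Consider the Lipschitz function
$$\rho_\infty=\min\big(0,\ \max\{-1,\,-X,\,X-4,\,\log|4z_1/x|,\,\log|z_2|,\dots,\log|z_{n-1}|\}\big),$$
set equal to $0$ where $x=0$. It is psh where it is negative. We write $\operatorname{lip}$ for the pointwise Lipschitz constant.

The building block of the example is the following.

**Proposition 3.2.** *For large $L$ there are a continuous function $\rho_L:\mathbb C^n\to[-1,0]$, supported in a fixed ball and psh on $W=\{\rho_L<0\}$, a set $\Gamma\subset W$ containing $0$, and a point $a_L\in\Gamma$, with the following properties.*

(a) *As $L\to\infty$, we have $\rho_L\to\rho_\infty$ uniformly, $a_L\to a$, and $\sup_\Gamma|z_{n-1}|\to0$.*

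(b) *At each point of $W$, either $\operatorname{lip}\rho_L\le C|\rho_L|^{-C}$, or there is $j$ with $|\rho_L|\le Ct_j$ and $\operatorname{lip}\rho_L\le e^{CL_j}$. Here $C$ depends only on $n$.*

(c) *If $u\le0$ is psh near $\Gamma$ and $u\le\log|z|+O(1)$ near $0$, then $u(a_L)\le-\eta/4$.*

The set $\Gamma$ will be a curve with $J$ families of branches through $0$. We construct $W$ from a thin tube around $\Gamma$ and a thicker region near $0$ in which the branches merge.

*Proof.* Put $K=L^{1/5}$ and $D=\lceil K^3\rceil$. We shall use the relations
$$\log L\ll\kappa^{-n}\ll K,\qquad K/\kappa\ll K^2\ll D\kappa,\qquad D/\kappa\ll L,$$
where $\ll$ means that the ratio tends to $0$ as $L\to\infty$.

**Step 1: the curve.** For $x\ne0$, use the coordinates
$$\zeta=y_1=z_1/x,\qquad y_i=e^{10D}z_i/x\quad(2\le i\le n-1).$$
Set $\sigma=\frac1D\log|\zeta|$ and
$$\zeta_j=e^{Dt_j}\zeta,\qquad Z_j=\zeta_j^{\,L_jm_j^{n-2}},\qquad F_j=\frac{1-Z_j}{1+Z_j},\qquad\Pi=\prod_jF_j.$$
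Then $\log|Z_j|=D\eta_j(1+\sigma/t_j)$. At a given $\zeta$, all indices but at most one satisfy $|1+\sigma/t_j|\ge\frac12$, and for these
$$F_j=\pm1+O(e^{-D\kappa/2}).\tag{3.2}$$

Define
$$R_i=\sum_j(1-F_j^2)\,\zeta_j^{\,m_j^{i-1}}\quad(2\le i\le n-2),\qquad R_{n-1}=\sum_j(1-F_j^2)\big(j+e^{-K/\eta_j}\zeta_j^{\,m_j^{n-2}}\big).$$
The powers of $\zeta_j$ occurring here have modulus at most $2$ when $|\zeta|\le1$. With $\xi=x^{-D}\Pi$, let
$$p=\big(\Pi-\zeta x^D,\ (y_i-R_i)_{2\le i\le n-1}\big),\qquad q=\big(4(\xi-\zeta),\ (z_i-e^{-10D}xR_i)_{2\le i\le n-1}\big).$$
For $-1\le X\le4$ we have $\log\|p\|=\log\|q\|+O(D)$. The curve is
$$\Gamma=\{0\}\cup\{x\ne0,\ |\zeta|<1,\ X<4,\ p=0\}.$$
On $\Gamma\setminus\{0\}$ we have $|\Pi|\le e^{4D}$. Hence $|R_i|\le CJ^2e^{8D}$ by (3.2), and $|z_i|\le e^{-D}$ for $2\le i\le n-1$.

We now prove (c). On the set $G=\{|\zeta|<1,\ |\Pi|<e^{4D}|\zeta|\}$, let $\tilde u(\zeta)$ be the maximum of $u$ over the $D$ points of $\Gamma$ corresponding to $\zeta$. These points have $x^D=\Pi/\zeta$. Put
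$$\beta_\pm=\frac1D\sum_j\log|1\mp Z_j|,$$
so that $X=\beta_+-\beta_--\sigma$ on $\Gamma$. The function
$$H=\tilde u-\beta_++\tfrac\eta4(\beta_-+\sigma)$$
is subharmonic off the zeros of $\Pi$. It is bounded above near them, because $u\le X+O(1)$ there, so it extends subharmonically to $G$.

On $|\zeta|=1$ we have $\beta_\pm=\eta+o(1)$. On the rest of $\partial G$ we have $\beta_-+\sigma=\beta_+-4$. There also $\beta_+\ge-o(1)$, since $|1-Z_j|\le\frac12$ would force $|\Pi/\zeta|\le3$. The maximum principle therefore gives
$$H\le-\eta+\eta^2/4+o(1).$$
At $\zeta=e^{-2D}$ we have $\beta_\pm=o(1)$ and $\sigma=-2$, so $\tilde u\le-3\eta/8+o(1)$. Let $a_L$ be the point of $\Gamma$ over this $\zeta$ with $x=e^2\Pi^{1/D}$. Then $a_L\to a$, and (c) follows.

**Step 2: the outer function.** Put $\theta=t_J/L_J$ and
$$\Phi=\max\Big\{0,\ \frac L{20}\Big(2+\frac\sigma{t_1}\Big),\ \max_j\Big(L_j+\frac{m_j}D\log|Z_j(1-Z_j)|\Big)\Big\}.$$
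This is a subharmonic function of $\zeta$. For $|\zeta|\le1$, the $j$-th term is at most $4L_j$, and it is negative if $\sigma\le-3t_j$. If $\sigma\ge-\frac32t_1$, then $\Phi\ge L/40$. Define
$$\sigma^+=\frac1D\log|\xi|+\theta\Phi-4t_J,\qquad f^+=\log\|q\|+16\Phi,$$
$$\rho^+=\max\{-1,\ X-4,\ \log|\zeta|,\ \sigma^+,\ f^+\},$$
with $\rho^+=+\infty$ at the poles of $\Pi$. The function $\rho^+$ is psh on the open set $V^+=\{X>-1,\ \rho^+<0\}$. This set lies in a fixed ball and contains $\Gamma\cap\{X>-1\}$.

**Step 3: the branches through the origin.** On the disjoint cones
$$U_j=\{x\ne0,\ |y_{n-1}-j|<\tfrac13\},$$
use the coordinates $\hat y=(\zeta_j,\,y_2,\dots,y_{n-2},\,e^{K/\eta_j}(y_{n-1}-j))$. Put
$$g_j=\big(\hat y_1^{m_j}-\hat y_2,\ \dots,\ \hat y_{n-2}^{m_j}-\hat y_{n-1},\ \hat y_{n-1}^{L_j}-1\big).$$
These formulas make sense whenever $x\ne0$. By downward induction on $i$,
$$|\hat y_{n-1}|^{L_j}\le1+\|g_j\|,\qquad|\hat y_i|^{m_j}\le1+n\|g_j\|\quad(i\le n-2).\tag{3.3}$$

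*Claim.* Let $x\ne0$ and $X\le-\kappa/10$.

(i) If $\|g_j\|\le e^{-K^2/2}$, then $z\in U_j$, $|Z_j-1|\le e^{-K^2/3}$, and
$$\log(\|p\|+e^{-4K^2})=\log(\|g_j\|+e^{-4K^2})+o(K^2).$$

(ii) If $z\in V^+\cup\Gamma$, then $\|q\|\le e^{-L/3}$, and $\|g_j\|<e^{-3K^2}$ for some $j$.

To see this, let $r=(Z_j-1,\ (\hat y_i-\zeta_j^{\,m_j^{i-1}})_{2\le i\le n-1})$. If one of $\|r\|,\|g_j\|$ is at most $e^{-K^2/3}$, all the monomials involved are bounded. Successive substitution then shows that each of the two norms is at most $L^C$ times the other.

Put $\epsilon=e^{-D\kappa/20}$. If $|Z_j-1|\le\frac12$, then $|F_j|\asymp|r_1|$, and (3.2) gives
$$p_1=\pm F_j+O(\epsilon),\qquad p_i=c_ir_i+O(J|F_j|+\epsilon)\quad(i\ge2).$$
Here $c_i=1$ for $i<n-1$, and $c_{n-1}=e^{-K/\eta_j}$. So $\|p\|+\epsilon$ and $\|r\|+\epsilon$ agree up to a factor $e^{2K/\kappa}$. This proves (i).

In case (ii) we have $|\xi|\le2$, so $|\Pi|\le2e^{-D\kappa/10}$. By (3.2), $|Z_j-1|\le\epsilon$ for some $j$. Then $\Phi\ge L/40$, whence $\|q\|\le e^{-L/3}$ and $\|p\|\le\epsilon$. The comparisons above give (ii).

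On $U_j\cap\{X<-\kappa/10\}$, put $P=\frac12\log\|p\|-K^2$ and
$$\Psi_j=\begin{cases}\log\|g_j\|&\text{if }\|g_j\|>e^{-K^2},\\ \max(\log\|g_j\|,P)&\text{if }e^{-3K^2}\le\|g_j\|\le e^{-K^2},\\ P&\text{if }\|g_j\|<e^{-3K^2}.\end{cases}$$
By (i), $P<\log\|g_j\|$ on the outer interface and $P>\log\|g_j\|$ on the inner one. Thus $\Psi_j$ is psh, and $\Psi_j\le\log^+\|g_j\|$.

**Step 4: the inner function.** Put $y'=(y_1,\dots,y_{n-2})$ and $\nu=\theta L/100$. By (3.1),
$$\nu K\ge t_1\kappa^nK/100\gg t_1.$$
Define
$$\phi=X+\tfrac12\log^+\|y'\|+\tfrac12\sum_i\eta_i\log|y_{n-1}-i|+K/3,$$
$$\sigma_j=\nu X+\theta L_j/2-t_j-4t_J,\qquad f_j=X+\tfrac32\eta_j+\frac{\Psi_j}{4m_j}.$$
On $\{X<-\kappa/10\}$, let
$$\rho^-=\max\{-10t_1,\ \|z\|-2,\ \nu\phi\}$$
outside the cones. On $U_j$, add $\sigma_j$ and $f_j$ to this maximum.

We have the estimates
$$f_j\le X+\tfrac14\log^+\|y'\|+K/4+1\quad\text{on }U_j,$$
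$$\phi\ge X+\tfrac12\log^+\|y'\|+K/3-1\quad\text{off the cones.}$$
Hence $\sigma_j$ and $f_j$ are smaller than $\nu\phi$ near the points of $\partial U_j$ where $\phi\le0$.

As $x\to0$ with $z$ bounded, the functions $\phi,\sigma_j,f_j$ tend to $-\infty$ uniformly; for $\phi$ we use $\eta\le\frac12$. So $\rho^-=\max\{-10t_1,\|z\|-2\}$ near $\{x=0\}$. It follows that $\min(\rho^-,0)$ is continuous, and that $\rho^-$ is psh where it is negative.

By (3.3),
$$\phi\le-K/7\quad\text{wherever }\|g_j\|\le1.\tag{3.4}$$
Together with (ii), this shows that $\rho^-<0$ on $\Gamma\cap\{X<-\kappa/10\}$.

**Step 5: gluing.** Choose a continuous function $\tilde\eta(y_{n-1})\in[\kappa,\frac12]$ equal to $\eta_j$ on $U_j$. Put $s=1+X/\tilde\eta$, with $s=-\infty$ at $x=0$.

Suppose that $\frac15\le s\le\frac45$ and $\min(\rho^+,\rho^-)<0$. We claim that, for some $j$,
$$z\in U_j,\qquad\|g_j\|<e^{-3K^2},\qquad\|q\|\le e^{-L/3}.$$
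If $\rho^+<0$, this is (ii). If $\rho^-<0$, then $\phi<0$ forces $z$ into some $U_j$. Then $f_j<0$ gives $\Psi_j<-2L$, and the claim follows.

At such a point $|\xi|\asymp1$, so $|1-Z_j|\asymp|x|^D$. The $j$-th term of $\Phi$ is therefore $L_j(s+o(1))$, while all the other terms are at most $L_j/8$. Also $\frac1D\log|\xi|=-t_j+O(e^{-K^2/3})$, and $2\Psi_j=\log\|q\|+o(L)$. We obtain
$$\sigma^+-\sigma_j=\theta L_j\big(s-\tfrac12+o(1)\big)+\nu|X|,\qquad\nu|X|\le\theta L_j/100,$$
$$f^+=8m_jf_j+L_j(8s-4+o(1)).$$

Both $\sigma^+$ and $\sigma_j$ lie in $[-6t_j,0)$. The remaining entries of the two maxima are smaller; for $\nu\phi$ this follows from (3.4). So $\rho^+=\max(\sigma^+,f^+)$ and $\rho^-=\max(\sigma_j,f_j)$. Consequently:

- If $s\le\frac13$ and $\rho^-<0$, then $f^+<-L_j$ and $\sigma^+<\sigma_j$, so $\rho^+<\rho^-$.
- If $s\ge\frac23$ and $\rho^+<0$, then $f_j<-\kappa/8$ and $\sigma_j<\sigma^+$, so $\rho^-<\rho^+$.

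We may therefore define
$$\rho_L=\begin{cases}\min(0,\rho^-)&\text{if }s<\frac14,\\ \min(0,\max(\rho^-,\rho^+))&\text{if }\frac14\le s\le\frac34,\\ \min(0,\rho^+)&\text{if }s>\frac34.\end{cases}$$
This function is continuous, psh where negative, supported in a fixed ball, and negative on $\Gamma$.

To complete (a), fix $\varepsilon>0$ and let $L$ be large. If $\rho_L\le-\varepsilon$, then $s>\frac34$, because $\rho^-\ge-10t_1$. Moreover $|\xi|\le e^{-D\varepsilon/2}$, so $|\zeta|<\frac12$. If instead $\rho_\infty\le-\varepsilon$, then $X\ge\varepsilon$ and $|\zeta|<\frac14$.

In both cases $\Phi=0$, $\Pi=1+o(1)$, $R_i=o(1)$ and $\xi=o(1)$. So $\rho_L=\rho_\infty+o(1)$ at such points, and (a) follows.

**Step 6: proof of (b).** It suffices to consider the entries that realize the maxima. We first treat $\rho^+$ on $V^+$.

*Case $\sigma\ge-\frac32t_1$.* Here $|\xi-\zeta|\le e^{-L/3}$, so $|\xi|\asymp1$ and $|1\pm Z_i|\ge e^{-6D}$ for all $i$. The Lipschitz constants of $q$, $\log|\xi|$ and $\Phi$ are thus at most $e^{CD}$.

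Let $j$ be the largest index with $\sigma\ge-3t_j$. Then $\Phi\le4L_j$ and $|\rho^+|\le|\sigma^+|\le8t_j$. Where $f^+\ge-1$ we have $\|q\|\ge e^{-65L_j}$. Hence $\operatorname{lip}\rho^+\le e^{CL_j}$.

*Case $\sigma<-\frac32t_1$.* Now all $|Z_i|\le e^{-D\kappa/2}$. So $\Pi-1$, the $R_i$, and their derivatives are $o(1)$. We have
$$|x|^{-D}\le3,\qquad|\rho^+|\le X+1/D,\qquad\operatorname{lip}q\le C(1+D|x|^{-D})\le C/|\rho^+|.$$
If $\Phi$ vanishes near the point, the first alternative of (b) holds.

Otherwise $\sigma\ge-3t_1$, $\Phi\le4L_1$ and $\operatorname{lip}\Phi\le L^C$. Since $|\xi-\zeta|\le e^{-16\Phi}/4$, we get
$$\operatorname{lip}\rho^+\le L^Ce^{16\Phi},\qquad|\rho^+|\le7t_1+e^{-16\Phi}/D.$$
If the first summand on the right is the larger, the second alternative holds with $j=1$. If not, the first alternative holds, because $D\ge L^{3/5}$.

We now treat $\rho^-$. Always $|\rho^-|\le10t_1$, so a Lipschitz bound $e^{CL_1}$ suffices.

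*The entry $\nu\phi$.* Where it is active, $\phi\ge-K$. We can write $\phi-K/3$ as a combination of
$$\log|x|,\qquad\log\|(x,xy')\|,\qquad\log|xy_{n-1}-ix|\quad(1\le i\le J),$$
with coefficients at least $\kappa/2$ and of sum $1$. The arguments of these logarithms are linear in $z$, with coefficients at most $e^{CD}$. Each logarithm is at most $CD$, hence at least $-CD/\kappa$. Therefore $\operatorname{lip}\phi\le e^{CD/\kappa}\le e^L$.

*The entries $\sigma_j$ and $f_j$.* Where one of them is active, $X\ge-CD$, so $\operatorname{lip}\hat y\le e^{CD}$. This settles $\sigma_j$. If $f_j$ is active, then
$$\Psi_j\ge-4m_jX-6L_j-1.$$
For $X\le-1$ this gives $\Psi_j=\log\|g_j\|>0$, and $\operatorname{lip}f_j\le e^{CD}$ by (3.3). For $X\ge-1$ it gives $\Psi_j\ge-7L_j$, so $\operatorname{lip}f_j\le e^{CL_j}$, while $|\rho^-|\le|\sigma_j|\le6t_j$. This proves (b). ∎

*Proof of Theorem 1.4.* Let $C$ be the constant in Proposition 3.2(b), and apply Lemma 3.1 with $A=2C$. We first check that the resulting functions $\rho_L$ have a common modulus of continuity:
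$$|\rho_L(z)-\rho_L(z')|\le C'h(\Lambda)\quad\text{if }|z-z'|=e^{-\Lambda}\text{ and }\Lambda\text{ is large}.\tag{3.5}$$

Consider a point where $|\rho_L|\ge2Ch(\Lambda)$. The first alternative of (b) gives $\operatorname{lip}\rho_L\le C''\Lambda^{nC}$, because $h(\Lambda)\ge\Lambda^{-n}$. The second gives $h(AL_j)\ge t_j>h(\Lambda)$, so $AL_j<\Lambda$ and $\operatorname{lip}\rho_L\le e^{\Lambda/2}$. Thus $\min(\rho_L,-2Ch(\Lambda))$ is Lipschitz with constant $O(e^{\Lambda/2})$. This proves (3.5).

It remains to place infinitely many of these pieces in one domain. For $k\ge2$, let $\tau_k=4^{-k}$, and let $\Delta_k\subset\mathbb C$ be the disc of centre $\tau_k$ and radius $\tau_k/2$. These discs have disjoint closures. Take a smooth cutoff $\chi$ supported in $\{|v|\le\frac14\}$ and equal to $1$ near $0$. For a small $c_0>0$, put
$$Q(v)=|v|+c_0\sum_k\tau_k\,\psi(v/\tau_k-1),\qquad\psi=\chi\cdot\max(\log|\cdot|,-2/c_0).$$
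The Laplacian of $|v|$ is $1/|v|$, and that of $\psi$ is bounded below independently of $c_0$. So $Q$ is subharmonic for small $c_0$. It is Lipschitz, equals $|v|$ outside the discs and near their boundaries, and satisfies $Q(\tau_k)=-\tau_k$. We regard $Q$ as a function of $z_{n-1}$.

Let $w_k$ be the point with $z_{n-1}=\tau_k$ and all other coordinates $0$. Put $\epsilon_k=\tau_k/100$. The function $\rho_\infty$ does not depend on $z_{n-1}$ for $|z_{n-1}|\le1/e$. By Proposition 3.2(a), we can therefore choose $L=L(k)\to\infty$ so that $\rho_k(z)=\rho_L(z-w_k)$ satisfies
$$|\rho_k-\rho_\infty|\le\epsilon_k\quad\text{on the slab }\Sigma_k=\{z_{n-1}\in\Delta_k\},$$
and so that $\Gamma+w_k\subset\Sigma_k\cap\{Q\le-\tau_k/2\}$. Define
$$\rho=\begin{cases}\rho_\infty+Q&\text{outside the slabs},\\ \max\{\rho_\infty+Q,\ 2\rho_k+\max(Q+4\epsilon_k,0)\}&\text{on }\Sigma_k.\end{cases}$$

Near $\partial\Sigma_k$, the inequality $\rho_\infty+Q<0$ implies $\rho_\infty\le-\tau_k/2$, and then the second entry is the smaller one. So $\min(\rho,0)=\min(\rho_\infty+Q,0)$ there. Since the slabs are convex, $\min(\rho,0)$ inherits the modulus of continuity (3.5). Hence $\Omega'=\{\rho<0\}$ is a bounded open set, and each of its components satisfies $-\rho\le C''h(\log1/\delta)$ near its boundary.

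Next we check that $\rho$ is psh on $\Omega'$.

- On $\Omega'\cap\Sigma_k$ we have $\rho_k<0$, so the second entry is psh. The first entry is psh where $\rho_\infty<0$. Where $\rho_\infty=0$, it is strictly smaller than the second.
- At a point of $\Omega'$ outside the slabs, $\rho_\infty<0$ and $\rho=\rho_\infty+Q$ in a neighbourhood. This includes points with $z_{n-1}=0$: near such a point, the second entry is inactive for all large $k$.

Let $\Omega$ be the component of $\Omega'$ containing $a$. It is $h$-hyperconvex. We have $\Gamma+w_k\subset\Omega'$, and the points $a_k=a_{L(k)}+w_k$ tend to $a$.

Consider the Green function with pole $w_k$ of the component containing $w_k$, extended by $0$ to the rest of $\Omega'$. By Proposition 3.2(c), its value at $a_k$ is at most $-c/4$. So, for large $k$,
$$w_k\in\Omega\qquad\text{and}\qquad G_{w_k}(a_k)\le-c/4.$$

Finally, $w_k\to0$ and $\rho(0)=0$, so $0\in\partial\Omega$. By [Cz], $G_{w_k}\to0$ in capacity. These functions are locally uniformly bounded for large $k$, so they also tend to $0$ in $L^1_{loc}$. The convergence is not uniform near $a$. ∎

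*Proof of Corollary 1.5.* We have $\int_L^{L^2}dx/(x\log x)=\log2$. For the first assertion, apply Theorem 1.3 with
$$h(L)=\max\Big(L^{-n},\ \sup_{\delta\le e^{-L}}|\rho|\Big)=o\big((L\log L)^{1-n}\big).$$
For the second, apply Theorem 1.4 with $h(L)=(L\log L)^{1-n}$. ∎

## References

[AE] H. Aikawa and M. Essén, *Potential Theory: Selected Topics*, Lecture Notes in Math. 1633, Springer, 1996.

[B1] Z. Błocki, Estimates for the complex Monge–Ampère operator, *Bull. Polish Acad. Sci. Math.* 41 (1993).

[B2] Z. Błocki, The Bergman metric and the pluricomplex Green function, *Trans. Amer. Math. Soc.* 357 (2005).

[Ch] B.-Y. Chen, Bergman kernel and hyperconvexity index, *Anal. PDE* 10 (2017).

[CX] B.-Y. Chen and Y. Xiong, Quantitative hyperconvexity and the Bergman distance, arXiv:2610.34339.

[CZ] B.-Y. Chen and Z. Zheng, Log-hyperconvexity index and Bergman kernel, arXiv:2206.10133.

[Co] D. Coman, Boundary behavior of the pluricomplex Green function, *Ark. Mat.* 36 (1998), 341–353.

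[Cz] R. Czyż, Convergence in capacity of the pluricomplex Green function, *Univ. Iagel. Acta Math.* 43 (2005), 41–44.

[De] J.-P. Demailly, Mesures de Monge–Ampère et mesures pluriharmoniques, *Math. Z.* 194 (1987).

[H1] G. Herbort, The pluricomplex Green function on pseudoconvex domains with a smooth boundary, *Internat. J. Math.* 11 (2000).

[H2] G. Herbort, The pluricomplex Green function on some regular pseudoconvex domains, *Ann. Polon. Math.* 110 (2014).

[K1] C. O. Kiselman, The partial Legendre transformation for plurisubharmonic functions, *Invent. Math.* 49 (1978).

[K2] C. O. Kiselman, Attenuating the singularities of plurisubharmonic functions, *Ann. Polon. Math.* 60 (1994).

[Kl] M. Klimek, *Pluripotential Theory*, Oxford University Press, 1991.

[La] R. Lazarsfeld, *Positivity in Algebraic Geometry I*, Springer, 2004.

[NT] Nguyen Quang Dieu and P. J. Thomas, Convergence of multipole Green functions, arXiv:1407.0417.
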